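# Seiberg-Witten invariants and Arnold's neighborhood of a cubic through nine points

Claude

*Autonomous unpublished manuscript*

## Introduction

On a $4$-manifold with $b_2^+=1$, the transition formula for Seiberg-Witten invariants forces certain homology classes to be represented by curves. It is natural to ask whether the complex geometry of a suitably general surface is subject to any further constraints. Friedman and Morgan [8] raised this question for the Hilbert schemes of a general ruled surface. We study a transcendental question of the same kind for rational surfaces, and find that the constraint coming from gauge theory is exactly sharp.

Let $X$ be the blowup of $\mathbb P^2$ at nine points of a smooth cubic, and let $D$ be the proper transform of the cubic. Its normal bundle $N$ has degree zero. Arnold [2] proved that, if $N$ satisfies a Diophantine condition, then a neighborhood of $D$ in $X$ is isomorphic to a disk bundle in $N$. Thus $X$ shares an open set with an elliptic ruled surface. The theorem underlies the work of Brunella [3] on semipositivity of $-K_X$ and the gluing construction of $K3$ surfaces by Koike and Uehara [10]. Filip and Tosatti [7] have shown that some arithmetic condition on $N$ is needed, although semipositivity itself always holds [4].

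Arnold's proof is a small divisor argument, and does not say how far the neighborhood extends. Koike and Uehara showed that there is a largest such neighborhood $W$. They asked whether $X-W$ has volume zero, and how its volume depends on the nine points [10, end of Section 2]. We answer both questions when $N$ is Diophantine and *resonant*, meaning that its powers are not dense in $\operatorname{Pic}^0D$. This case includes every configuration of nine points of $\mathbb P^2(\mathbb Q)$ with $N$ of infinite order. With a natural normalization of the volume, the answer is
$$\operatorname{vol}(X-W)=\tfrac12\bigl(1-\operatorname{dist}(\lambda,E_8)^2\bigr),$$
where $\lambda\in (E_8\otimes\mathbb R)/E_8$ is read off from the nine points. So the volume is positive unless $\lambda$ is one of the $135$ classes of deep holes of $E_8$. For nine rational points, $W$ has full measure exactly when the real cubic has an oval containing four or eight of them. We do not treat nonresonant $N$. Nor do we prove the conjecture on Hilbert schemes in [8], or its analogue for blowups of the plane.

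In Section 1 we define $W$ and $\lambda$ and state the theorem. In Section 2 we use the imaginary part of the holomorphic $2$-form on $X-D$ as a symplectic form, and deduce a lower bound for the volume from the results of Taubes [13] and Li and Liu [12]. In Section 3 we replace $D$ by other elliptic curves, by means of the Hopf transform of Abasheva and Déev [1]. The main point is that, in the resonant case, the new curves can be made to approach a nodal curve, while $X-D$ and $W-D$ do not change. Section 4 gives a version of Arnold's theorem which is uniform in this limit. In Section 5 we show that the neighborhood continues until it fills $X$ or reaches a vanishing cycle, and that such a vanishing cycle produces one of the classes detected in Section 2. Section 6 works out the real case.

## 1. Linear neighborhoods and periods.

By a *pair* $(X,D)$ we mean a rational surface $X$ with a smooth elliptic curve $D\in|-K_X|$, such that $D^2=0$ and $N=\mathcal O_D(D)$ has infinite order. Set $U=X-D$. An exceptional curve meets $D$ transversally at one point, so $U$ is simply connected. Let $\Omega$ be a meromorphic $2$-form with divisor $-D$ and let $\sigma=\operatorname{Im}\Omega$. Volumes are computed using
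$$\tfrac14\Omega\wedge\bar\Omega=\tfrac12\sigma\wedge\sigma .$$

Write $D=\mathbb C/(\mathbb Z+\mathbb Z\tau)$. The complement of the zero section in $N$ is $\mathbb C^2/\Lambda$, where $\Lambda$ has a basis of the form $(1,0),(0,1),(\tau,\beta)$. We denote the coordinates on $\mathbb C^2$ by $(x,t)$ and put $z=e^{2\pi ix}$, $y=e^{2\pi it}$. The zero section is then $y=0$. The function
$$\ell=\operatorname{Im}t-\frac{\operatorname{Im}\beta}{\operatorname{Im}\tau}\operatorname{Im}x$$
vanishes on $\Lambda$. Its level sets are $3$-tori foliated by parallel complex lines, and the leaves are dense since $N$ has infinite order. Let $N_T$ be the disk bundle $\{\ell>T\}$, including the zero section.

A *linear neighborhood* of $D$ is the image of an open holomorphic embedding $\Phi\colon N_T\to X$ which is the identity on $D$. We call $N$ *Diophantine* if $\operatorname{dist}(n\beta,\mathbb Z+\mathbb Z\tau)\ge cn^{-\nu}$ for some $c,\nu>0$ and all $n\geq1$. By Arnold's theorem [2], linear neighborhoods then exist.

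**Lemma 1.1.** *Let $\Phi\colon N_T\to X$ be a holomorphic map which is the identity on $D$ and an isomorphism near $D$, and suppose that $\Phi^{-1}(D)=D$.*

(i) *$\Phi^*\Omega$ is a nonzero constant multiple of $dx\wedge dt$. The germ of $\Phi$ along $D$ is unique up to multiplying $y$ by a constant.*

(ii) *$\Phi$ is an open embedding.*

*Proof.* The coefficient of $y^n$ in a holomorphic function near the zero section is a section of $N^{-n}$, so such a function is constant. This proves the first statement. For the second, write an automorphism of the germ which fixes $D$ pointwise as $(x+a,yb)$, and apply the same remark to $a$ and $b$.

By (i), $\Phi$ is a local isomorphism. Suppose that it is not injective, and let $T_0>T$ be minimal such that it is injective on $N_{T_0}$. It is not injective on the compact set $\overline{N_{T_0}}$, since otherwise it would be injective on a neighborhood of that set. So there are distinct $a,b\in\overline{N_{T_0}}$ with the same image. As $\Phi$ is open, both lie on $L=\{\ell=T_0\}$.

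Let $g$ be the local isomorphism with $g(a)=b$ and $\Phi\circ g=\Phi$. Then $\ell\circ g\le T_0$ wherever $\ell\ge T_0$. On the leaf through $a$, the harmonic function $\ell\circ g$ has a maximum at $a$, and so is constant near $a$. Thus the closed set of double points of $\Phi|L$ is open in each leaf, and must be all of $L$.

There are no triple points, since three half-neighborhoods of a point cannot be disjoint. Hence $\Phi$ identifies $L$ with itself by a free involution, and $\Phi(\overline{N_{T_0}})$ is open and closed in $X$. It follows that $X$ is the disjoint union of a disk bundle over a torus and a closed $3$-manifold. This is impossible, since $X$ has Euler characteristic $12$. ∎

In particular the linear neighborhoods are nested. We denote their union by $W$.

Let $P\subset\mathbb C$ be the group of periods of $\Omega$ on the boundary $3$-torus of a tubular neighborhood of $D$. Up to a scalar, $P=\mathbb Z+\mathbb Z\tau+\mathbb Z\beta$, which has rank three. Thus $N$ is resonant if and only if $P$ is not dense. In this case we multiply $\Omega$ by a constant, unique up to sign, so that
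$$\overline P=\mathbb R+i\mathbb Z .$$
We keep this normalization throughout.

The map $H_2(U;\mathbb Z)\to D^\perp/\mathbb ZD$ is surjective, and its kernel is the image of the second homology of the $3$-torus. The target is the negative definite $E_8$ lattice, and we write $|v|^2=-v\cdot v$. Integration of $\sigma$ therefore defines a homomorphism $E_8\to\mathbb R/\mathbb Z$. As $E_8$ is unimodular, this is intersection with a point
$$\lambda\in(E_8\otimes\mathbb R)/E_8 .$$
Recall from [5, Chapter 4] that $\operatorname{dist}(\lambda,E_8)\le1$. Equality holds exactly at the deep holes, the $135$ classes $v/2$ with $|v|^2=4$.

**Theorem 1.2.** *Let $(X,D)$ be a pair such that $N$ is Diophantine and resonant. Then*
$$\operatorname{vol}(X-W)=\tfrac12\bigl(1-\operatorname{dist}(\lambda,E_8)^2\bigr).$$

The left side is the infimum of $\operatorname{vol}(X-W')$ over the linear neighborhoods $W'\Subset W$. We estimate these volumes from below in Section 2 and from above in Sections 3–5.

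## 2. The Seiberg-Witten obstruction.

On $W-D$ the form $\sigma$ has constant coefficients. Its values on $\Lambda\times\Lambda$ generate $\mathbb Z$. Hence its radical in $\Lambda$ is generated by a primitive vector $\gamma_1$, and $\sigma$ is unimodular on $\Lambda/\mathbb Z\gamma_1$. The linear form $\sigma(\gamma_1,\cdot)$ vanishes on $\Lambda$, so it is a nonzero multiple of $\ell$. In other words, translation along $\gamma_1$ is a free Hamiltonian circle action on $W-D$, with moment map a multiple of $\ell$.

Given $W'\Subset W$, collapse the circle orbits in the boundary of $X-W'$. The result is the symplectic cut [11], a closed symplectic $4$-manifold $(M,\sigma)$, which we also write as $M(W')$. The boundary becomes a symplectic torus $F$, with $F^2=0$ and $\sigma(F)=1$. Call $e\in H_2(M;\mathbb Z)$ a *section class* if $e^2=-1$ and $e\cdot F=1$.

**Lemma 2.1.** *The manifold $M$ is simply connected, $b_2^+(M)=1$, and its canonical class is $K=-F$. Each section class $e$ determines a lift $\lambda_e\in E_8\otimes\mathbb R$ of $\lambda$, every lift occurs, and*
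$$\operatorname{vol}(X-W')=\sigma(e)+\tfrac12\bigl(1-|\lambda_e|^2\bigr).\tag{2.1}$$

*Proof.* The complement $M-F$ is diffeomorphic to $U$, with the same orientation. So $M$ is simply connected, some class meets $F$ once, and $F^\perp/\mathbb ZF$ is the same quotient $E_8$ of $H_2(U;\mathbb Z)$ as before. In particular $b_2^+=1$.

Choose a Hermitian metric on $U$ with volume form $\frac12\sigma^2$ which is translation invariant near $\partial W'$, and let $\omega_h$ be its fundamental form. The triple $\omega_h,\operatorname{Re}\Omega,\sigma$ is an $SU(2)$-structure. It gives an almost complex structure compatible with $\sigma$, whose canonical bundle is trivialized by $\omega_h+i\operatorname{Re}\Omega$. This trivialization is translation invariant near $\partial W'$. There it is homotopic to $d\zeta\wedge dw/w$, where $\zeta$ is a flat coordinate on $F$ and $w$ is a normal coordinate to $F$ in $M$. Thus $K=-F$.

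Since $K$ is characteristic, a class meeting $F$ once has odd square. Adding a multiple of $F$ gives a section class $e$. The orthogonal complement of $\mathbb Ze+\mathbb ZF$ maps isomorphically to $E_8$, and we can write
$$[\sigma]=e+(\sigma(e)+1)F+\lambda_e ,$$
where $\lambda_e$ is orthogonal to $e$ and $F$ and lifts $\lambda$. Squaring gives (2.1). For $v\in E_8$, the section class $e+v+\frac12|v|^2F$ gives the lift $\lambda_e-v$. ∎

**Proposition 2.2.** *Every section class satisfies $\sigma(e)\ge0$. Consequently*
$$\operatorname{vol}(X-W)\ge\tfrac12\bigl(1-\operatorname{dist}(\lambda,E_8)^2\bigr).$$

*Proof.* We use two standard facts about a closed symplectic $4$-manifold with $b_1=0$ and $b_2^+=1$. Index the $\operatorname{Spin}^c$ structures by classes $a$, starting from the canonical one.

First, if $a^2-K\cdot a\ge0$, the Seiberg-Witten invariants of $a$ in the two chambers differ by $\pm1$ [12]. Second, if the invariant of $a$ is nonzero in the chamber of Taubes' perturbation, then $\sigma(a)\ge0$ [13].

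Conjugation exchanges $a$ with $K-a$ and exchanges the chambers. Since $e^2-K\cdot e=0$, it follows that $\sigma(e)\ge0$ or $\sigma(K-e)\ge0$. The left side of (2.1) is positive, so $\sigma(e)>-\frac12$. Hence $\sigma(K-e)=-1-\sigma(e)<0$, and so $\sigma(e)\geq 0$. Now apply (2.1) to a section class with $|\lambda_e|$ minimal. ∎

This argument needs only the existence of $W$, and not the Diophantine condition. By (2.1), the opposite inequality will follow if either $\operatorname{vol}(X-W')$ or the area of some section class can be made arbitrarily small.

## 3. Changing the curve at infinity.

The group $\mathbb C^2/\Lambda$ is a $\mathbb C^*$-bundle over an elliptic curve in many ways, and each of them gives a compactification of $U$. This is the Hopf transform of [1], an analogue of the logarithmic transform. We need the following choice.

**Proposition 3.1.** *Let $(X,D)$ be as in Theorem 1.2. There exists $\nu$ such that, for an unbounded set of real numbers $Y>0$, there is a pair $(X',D')$ with the following properties.*

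(i) *$X'-D'=U$, and $D$ and $D'$ have the same punctured linear neighborhoods.*

(ii) *The parameters $\tau,\beta$ of $(X',D')$ satisfy $\operatorname{Im}\tau=Y$, $\beta\in\mathbb R$, and*
$$\operatorname{dist}(n\beta,\mathbb Z)\ge(Yn)^{-\nu}\qquad(n\ge1).\tag{3.1}$$

(iii) *In the corresponding coordinates, $\Omega=Y^{-1}dx\wedge dt$ and $\gamma_1=\pm(1,0)$.*

*Proof.* The group $P\cap\mathbb R$ has rank two, with basis $a,b$, say. The Diophantine condition gives $|ma+nb|\ge c_0H^{-\nu_0}$, where $H=\max(|m|,|n|)>0$ is the height of $ma+nb$. Two consecutive convergents of $a/b$ give a basis $\varepsilon,\varepsilon'$ of $P\cap\mathbb R$, with $\varepsilon>0$ arbitrarily small, $\varepsilon'$ bounded, and both heights $O(1/\varepsilon)$. Put $Y=1/\varepsilon$. Choose $\varpi\in P$ with $\operatorname{Im}\varpi=1$, so that $\varepsilon,\varepsilon',\varpi$ is a basis of $P$.

The map $\Omega\colon\bigwedge^2\Lambda\to P$ is an isomorphism. So $\Lambda$ has a basis $\gamma_1,\gamma_2,\gamma_3$ with
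$$\Omega(\gamma_1,\gamma_2)=\pm\varepsilon,\qquad\Omega(\gamma_3,\gamma_2)=\pm\varpi,\qquad\Omega(\gamma_1,\gamma_3)=\pm\varepsilon'.$$
Its first vector generates the radical of $\sigma$, as the notation suggests. Take linear coordinates $(x,t)$ with $\gamma_1=(1,0)$ and $\gamma_2=(0,1)$. Then $\gamma_3=(\tau,\beta)$, with $\tau=\pm Y\varpi$ and $\beta=\pm Y\varepsilon'$.

As $\operatorname{Im}t$ vanishes on $\Lambda$, it is a multiple of $\ell$. Choose the sign of $\gamma_2$ to make it a positive multiple, then that of $\gamma_1$ so that $\Omega=\varepsilon\,dx\wedge dt$, and then that of $\gamma_3$ so that $\operatorname{Im}\tau=Y$.

Adding the curve $D'=\{e^{2\pi it}=0\}$ to $U$ gives a compact complex surface $X'$ with $K_{X'}=-D'$ and $(D')^2=0$. It is simply connected and its plurigenera vanish, so it is rational. Statement (i) follows from the uniqueness in Lemma 1.1.

Finally, let $j$ be the integer nearest to $nY\varepsilon'$. Then $j=O(nY)$, so $n\varepsilon'-j\varepsilon$ has height $O(nY^2)$. This gives (3.1), with $\nu=2\nu_0+1$, for large $Y$. ∎

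Until the end of Section 5 we write $(X,D)$ for $(X',D')$ and assume that $Y$ is large. The volumes $\operatorname{vol}(X-W')$ and the manifolds $M(W')$ are unaffected. The positive constants $c,C$, and those implied by $O(\cdot)$, depend only on $\nu$ unless otherwise stated.

## 4. Linearization along a long annulus.

We begin with Arnold's iteration, keeping track of the dependence on $Y$. Let $v=(\tau,\beta)$, and set
$$\begin{aligned}
\mathcal S(\rho,T)&=\{\,|\operatorname{Im}x+Y/2|<\rho,\ \operatorname{Im}t>T\,\},\\
\mathcal A(\rho,T)&=\{\,|\operatorname{Im}x|<Y/2+\rho,\ \operatorname{Im}t>T\,\}.
\end{aligned}$$
Thus $\mathcal S$ and $\mathcal S+v$ are the two ends of $\mathcal A$. A bounded holomorphic map from one of these sets to $\mathbb C^2$ is *admissible* if it is $\mathbb Z^2$-periodic and tends to $0$ as $\operatorname{Im}t\to\infty$. We use the maximum norm on $\mathbb C^2$.

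**Lemma 4.1.** *Let $\varphi$ be admissible on $\mathcal S(1,T)$, with $|\varphi|\le cY^{-\nu}$ for $c$ sufficiently small, and let $G=\operatorname{Id}+v+\varphi$. Then there is a map $H\colon\mathcal A(\frac12,T+\frac12)\to\mathcal A(1,T)$, with $H-\operatorname{Id}$ admissible and bounded by $\frac14$, such that*
$$G\circ H=H\circ(\operatorname{Id}+v)\qquad\text{on }\mathcal S(\tfrac12,T+\tfrac12).$$

*Proof.* Suppose that $|\varphi|\le a$ on $\mathcal S(\rho,T)$. Expand $\varphi=\sum\varphi_{kn}z^ky^n$, where $k\in\mathbb Z$ and $n\ge1$. Put $q=e^{2\pi i\tau}$ and $m_{kn}=q^ke^{2\pi in\beta}$. The equation $h(\cdot+v)-h=\varphi$ has the solution
$$h=\sum\frac{\varphi_{kn}}{m_{kn}-1}\,z^ky^n .$$
The ratio $\max(1,|m_{kn}|)/|m_{kn}-1|$ is at most $2$ if $k\ne0$, and at most $(Yn)^\nu$ if $k=0$, by (3.1). Cauchy's inequalities bound each term of $h$ on $\mathcal S(\rho-d,T+d)$ and on its translate by $v$, and hence in between. Summing, with $\kappa=\nu+2$,
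$$|h|\le b:=CY^\nu d^{-\kappa}a\qquad\text{on }\mathcal A(\rho-d,T+d).$$

Assume that $a\leq b\le d^2$ and $d\le\frac1{16}$. Then $|Dh|\le d$ on $\mathcal A(\rho-2d,T+2d)$. By the contraction principle, the equation
$$\varphi'=\bigl[\varphi(\cdot+h)-\varphi\bigr]-\bigl[h(\cdot+v+\varphi')-h(\cdot+v)\bigr]$$
has an admissible solution on $\mathcal S(\rho-4d,T+4d)$, with $|\varphi'|\le2ab/d$. The equation says that
$$G\circ(\operatorname{Id}+h)=(\operatorname{Id}+h)\circ(\operatorname{Id}+v+\varphi').$$

Iterate with $d_j=2^{-j-4}$, so that $\sum4d_j=\frac12$. The successive bounds satisfy
$$Y^\nu a_{j+1}\le2Cd_j^{-\kappa-1}(Y^\nu a_j)^2 .$$
If $c$ is small, induction gives $Y^\nu a_j\le c\,2^{-(\kappa+2)j}$ and $b_j\le d_j^2$. The composites $(\operatorname{Id}+h_0)\circ\dots\circ(\operatorname{Id}+h_j)$ then have uniformly bounded derivatives, and converge to the required $H$. ∎

To apply the lemma we need a chart along $D$ whose size is controlled as $Y\to\infty$. We obtain it from a Weierstrass equation.

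Contract an exceptional curve of $X$, meeting $D$ at $p$. The result is a weak del Pezzo surface of degree one. Its anticanonical model is a surface $S\subset\mathbb P(1,1,2,3)$, with at worst rational double points, given by
$$\eta^2=4\xi^3-g_2(s,u)\xi-g_3(s,u).$$
Here $g_2,g_3$ are forms of degrees $4,6$, and $D=\{s=0\}$. Take the base point $o$ of the anticanonical pencil as origin on $D$. Since $N=\mathcal O_D(o-p)$, the point $p$ is $z=\alpha$, where $\alpha=e^{-2\pi i\beta}$ has absolute value one.

Let $G_2(q),G_3(q)$ be the invariants of the lattice $\mathbb Z+\mathbb Z\tau$. They are nonzero multiples of $1+240q+\cdots$ and $1-504q+\cdots$. Scale $u$ so that $g_i(0,1)=G_i(q)$. Add a multiple of $s$ to $u$ to remove the term $su^3$ from $g_2$. The remaining coefficients of monomials divisible by $s$ are not all zero, because of the singularities allowed on $S$. Scale $s$ so that the largest of them has absolute value one.

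The data $(g_2,g_3,\alpha)$ normalized in this way, with $|q|\le q_0$ for a small fixed $q_0$, form a compact set $B$, in which we allow $q=0$. The normalization has the following consequence:

$(*)$ *For no point of $B$ is there a point of $\mathbb P^1$ at which $g_2$ vanishes to order $4$ and $g_3$ to order $6$.*

Indeed, $g_2$ and $g_3$ would be multiples of powers of one linear form. That form would have to be $u$, contrary to our choice of scale for $s$.

Put $f=s/u$ and $g_i(f)=g_i(f,1)$. The map $(\omega,q)\mapsto(\omega^{-4}G_2(q),\omega^{-6}G_3(q))$ is a local isomorphism at $(1,0)$. So there is $\delta_0>0$, uniform on $B$, such that for $|f|<2\delta_0$
$$g_2(f)=\omega(f)^{-4}G_2(q(f)),\qquad g_3(f)=\omega(f)^{-6}G_3(q(f)).$$
Here $\omega(f)=1+O(f)$, $q(0)=q$, and $q(f)$ is small. The discriminant $\Delta=g_2^3-27g_3^2$ is $q(f)$ times a unit with uniformly bounded logarithm. Define
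$$\delta=\min\bigl(\{\delta_0\}\cup\{\,|f|:\Delta(f)=0\,\}\bigr).$$
As $\Delta(f)/\Delta(0)$ is a product of at most twelve factors $1-f/f_i$, we have
$$q(f)=q\cdot\bigl(1+O(f/\delta)\bigr),\qquad \log|q(f)/q|=O(1),\qquad\text{for }|f|\le\delta/2.\tag{4.1}$$

Finally, let
$$\theta(z)=\prod_{n\ge0}(1-q^nz)(1-q^{n+1}/z),\qquad R(z)=\theta(z/\alpha)/\theta(z),$$
so that $R(qz)=\alpha R(z)$.

**Proposition 4.2.** *There is a linear neighborhood $\Phi\colon N_{T-1/2}\to X$ with*
$$T=\frac1{2\pi}\log\frac1\delta+C\log Y,$$
*such that $(f\circ\Phi)/y$ restricts to $R(z)$ on $y=0$.*

*Proof.* The Tate parametrization
$$j(z,f)=\bigl(f:1:\omega^{-2}\wp(x):\omega^{-3}\wp'(x)\bigr),$$
where $\omega=\omega(f)$ and $\wp$ has nome $q(f)$, gives coordinates on $S$ along $D$ away from $o$. Near $o$ we use instead
$$j(s,u)=\bigl(s:u:\wp(1;g_2(s,u),g_3(s,u)):\wp'(1;g_2(s,u),g_3(s,u))\bigr).$$
This is a local isomorphism near $(0,0)$, uniformly on $B$. By the homogeneity of $\wp$, the two parametrizations are related by
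$$u=\omega(f)x,\qquad s=fu.$$

Remove a small disk around $z=1$ from $\mathbb P^1$, take the product with the $f$-disk, and glue in a neighborhood of $(0,0)$ in the $(s,u)$-plane by these formulas. We obtain a germ of a surface $\Sigma$ along the rational curve $\mathbb P^1=\{f=0\}\cup\{s=0\}$. The curve has self-intersection one. Blow up its point $z=\alpha$, to obtain a germ $\Sigma'$ in which it has self-intersection zero. The construction is holomorphic in the parameters near every point of $B$, including those with $q=0$.

In the total space of this family the rational curve has trivial normal bundle. By Kodaira's completeness theorem [9], its deformations are the fibers of a $\mathbb P^1$-bundle structure on a neighborhood. Hence there is an open embedding $J\colon\mathbb P^1\times\{|y|<c\}\to\Sigma'$ which is the identity on $\mathbb P^1$ and preserves the curves $z=0$ and $z=\infty$. Locally on $B$ it is holomorphic in the parameters. Since $B$ is compact, $c$ and all bounds on $J$ can be taken uniform.

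On $y=0$ the function $(f\circ J)/y$ has divisor $(\alpha)-(1)$. After rescaling $y$, it equals $(1-z/\alpha)/(1-z)$. The function $m(z)=R(z)(1-z)/(1-z/\alpha)$ is close to $1$ on $|\operatorname{Im}x|<Y/2+2$. On this annulus, and for $|y|<c\delta$, set
$$\Psi(z,y)=j\bigl(J(z,m(z)y)\bigr).$$
By (4.1), the only point of the relevant part of $\Sigma$ over $p$ is the one which we blew up, and $\wp$ has no pole there except at $z=1$. So $\Psi$ is a local isomorphism to $X$, with $\Psi^{-1}(D)=\{y=0\}$. For $|\operatorname{Im}x|\ge1$, the point $\Psi(z,y)$ has Tate coordinates
$$Z=z\bigl(1+O(y)\bigr),\qquad f=yR(z)\bigl(1+O(y)\bigr).\tag{4.2}$$
These estimates hold all along the annulus because $J$ extends over $z=0$ and $z=\infty$.

The Tate coordinates $(Z,f)$ and $(q(f)Z,f)$ define the same point. By (4.1) and (4.2), on $|\operatorname{Im}x+Y/2|<1$ and for $|y|<c\delta$ we have $\Psi\circ G=\Psi$, where
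$$G(z,y)=\Bigl(qz\bigl(1+O(y/\delta)\bigr),\ \alpha^{-1}y\bigl(1+O(y/\delta)\bigr)\Bigr).$$
In the coordinates $(x,t)$ this is $\operatorname{Id}+v+\varphi$, with $\varphi$ admissible and $\varphi=O(y/\delta)$. For $T$ as in the statement, Lemma 4.1 applies on $\mathcal S(1,T-1)$.

The map $\Psi\circ H$ descends to $\{\operatorname{Im}t>T-\frac12\}/\Lambda$. Since $H-\operatorname{Id}$ is admissible, it extends over the zero section to a map $\Phi$, which is the identity on $D$, is an isomorphism near $D$, and has the stated leading term. By Lemma 1.1, $\Phi$ is an embedding. ∎

## 5. The size of the neighborhood.

Let $W'=\Phi(N_T)$. Comparing residues along $D$ shows that
$$Y\Omega=\frac1{2\pi i}\,\frac{d\xi}{\eta}\wedge\frac{df}{f},\qquad\Phi^*(Y\Omega)=dx\wedge dt .$$
There are two cases, according to whether a singular member of the pencil comes close to $D$.

**Proposition 5.1.** *If $\delta<\delta_0$, then $M(W')$ has a section class $e$ with $\sigma(e)\le C(\log Y)/Y$.*

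*Proof.* Let $f_0$ be a zero of $\Delta$ with $|f_0|=\delta$. Then $q(f_0)=0$. Consider the elliptic surface obtained by resolving $S$ and blowing up $o$. Its fiber over $f_0$ has type $I_k$, and the vanishing cycle along the segment from $0$ to $f_0$ is the class of a circle $|Z|=\text{const}$.

Let $\Theta$ be a Lefschetz thimble over this segment, ending at a node of the fiber. We can choose it disjoint from the section over $o$, and equal to the circle $|Z|=e^{-4\pi}$ in each fiber near $f=0$. For small $r>0$, the set $\Theta_r=\Theta\cap\{|f|\ge r\}$ is a disk in $U$. The period of $d\xi/\eta$ on the vanishing cycle is $\omega(f)=1+O(f)$, and so
$$Y\int_{\Theta_r}\sigma=\pm\frac1{2\pi}\log\frac\delta r+O(1).\tag{5.1}$$

On the circle $\operatorname{Im}x=2$, the function $R$ has a single-valued logarithm, bounded together with its derivative. Put $T'=\frac1{2\pi}\log\frac1r$. As $r\to0$, the boundary of $\Theta_r$ is asymptotic to a curve
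$$\operatorname{Im}x=2,\qquad t=t_0-\frac1{2\pi i}\log R(z),\qquad\text{with }\operatorname{Im}t_0=T'.$$
It can therefore be moved to an orbit of $\gamma_1$ in the level $T'$, changing (5.1) by $O(1)$. Collapsing this orbit gives a sphere in $M(\Phi(N_{T'}))$, whose class $e$ we orient so that $e\cdot F=1$.

A Lefschetz thimble has self-intersection $-1$ with respect to the framing of its boundary defined by the fiber. That framing is obtained by varying $\arg f$, or equivalently $\operatorname{Re}t$, which moves an orbit to a disjoint orbit. Hence $e^2=-1$.

The cuts at different levels are identified by stretching the collar, and $e$ is then independent of $r$. Raising the level from $T$ to $T'$ increases $Y\sigma(e)$ by $T'-T$. Letting $r\to0$, we see that the sign in (5.1) is positive, and that in $M(W')$
$$Y\sigma(e)=T-\frac1{2\pi}\log\frac1\delta+O(1)=O(\log Y).\qquad∎$$

**Proposition 5.2.** *If $\delta=\delta_0$, then $\operatorname{vol}(X-W')\le C(\log Y)/Y$.*

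*Proof.* Let $\mu=Y^2\operatorname{vol}$ be the measure defined by $Y\Omega$. Then
$$\mu(X-W')=\lim_{r\to0}\Bigl(\mu\{|f|>r\}-\mu\bigl(W'\cap\{|f|>r\}\bigr)\Bigr).\tag{5.2}$$

Let $A(f)$ be the covolume of the period lattice of $d\xi/\eta$ on the fiber over $f$. The first term of (5.2) is the integral of $A(f)/(4\pi^2|f|^2)$ over $|f|>r$. For $|f|\le\delta_0/2$, (4.1) gives $A(f)=Y+O(Y|f|)$. So this region contributes $\frac Y{2\pi}\log\frac1r+O(Y)$.

On the remaining region set $s=1$, so that $|u|\le2/\delta_0$. Its contribution is $1/4\pi^2$ times the integral over this disk of the covolume of the lattice with invariants $g_2(1,u),g_3(1,u)$. Put $Q=\max(|g_2|^{1/4},|g_3|^{1/6})$. Reduction to the fundamental domain of the modular group bounds the covolume by
$$CQ^{-2}\log\bigl(CQ^{12}/|\Delta|\bigr).$$

By $(*)$, near each point of $B\times\{|u|\le2/\delta_0\}$, either $g_2$ is a unit times a monic polynomial in $u$ of degree at most $3$, or $g_3$ is a unit times one of degree at most $5$. Since $\frac53\cdot\frac{11}{10}<2$, the $L^{11/10}$ norm of $Q^{-2}$ is uniformly bounded. The polynomial $\Delta(1,u)$ has degree $12$, and its leading coefficient has absolute value comparable to $e^{-2\pi Y}$. Factoring it shows that the logarithm above has $L^{11}$ norm $O(Y)$. By Hölder's inequality the region contributes $O(Y)$. Thus
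$$\mu\{|f|>r\}\le\frac Y{2\pi}\log\frac1r+CY.\tag{5.3}$$

We compute the second term of (5.2) in the coordinates $(x,t)$, with $x$ in the cylinder $|\operatorname{Im}x|\le Y/2$, which has area $Y$. Let $b_r(x)$ be the area of
$$\{\,t\in\mathbb C/\mathbb Z:\operatorname{Im}t>T,\ |f\circ\Phi(x,t)|>r\,\},$$
minus $\frac1{2\pi}\log\frac1r$. For $x\ne o,p$, we have $b_r(x)\to\frac1{2\pi}\log|R(z)|-T$ as $r\to0$.

Let $d(x)$ be the minimum of $1$ and the distance from $x$ to $p$. For a constant $c'>0$, which may depend on $X$, we have $|f|\ge c'd(x)|y|$ whenever $|y|\le c'd(x)$. Hence $b_r(x)\ge\frac1\pi\log(c'd(x))$ for all $r$, and Fatou's lemma applies. The integral of $\log|R|$ over the cylinder is zero, because $|\alpha|=1$. Therefore
$$\liminf_{r\to0}\Bigl(\mu\bigl(W'\cap\{|f|>r\}\bigr)-\frac Y{2\pi}\log\frac1r\Bigr)\ge-YT.$$
Together with (5.2) and (5.3), this gives $\mu(X-W')\le YT+CY$. Here $T=O(\log Y)$, since $\delta=\delta_0$. ∎

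*Proof of Theorem 1.2.* Let $V=\frac12(1-\operatorname{dist}(\lambda,E_8)^2)$, which is nonnegative. For each large $Y$ given by Proposition 3.1, we have
$$\operatorname{vol}(X-W)\le V+C\,\frac{\log Y}{Y}.$$
If $\delta<\delta_0$ this follows from Proposition 5.1 and (2.1), and otherwise from Proposition 5.2. The left side is independent of $Y$. So it is at most $V$, and Proposition 2.2 gives equality. ∎

## 6. Real and rational configurations.

Suppose that $X$ is the blowup of nine real points of a smooth real cubic. The real locus of the cubic has one or two components. When there are two, the *oval* is the one containing no flex. Let $k$ be the number of the nine points on the oval, with $k=0$ if there is no oval.

**Corollary 6.1.** *Suppose that $N$ is Diophantine. Then it is resonant, and*
$$\operatorname{vol}(X-W)=\begin{cases}0,&k=4,8;\\ 1/4,&k=2,6;\\ 1/2,&k=0\text{ or }k\text{ odd}.\end{cases}$$
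*This applies whenever the cubic and the nine points are defined over a real number field and $N$ has infinite order.*

*Proof.* Take a real flex as origin, and write $D=\mathbb C/L$ so that the identity component of $D(\mathbb R)$ is the image of $\mathbb R$. Let $p_i\in\mathbb C$ represent the nine points. Let $e_i$ be the exceptional classes and $h$ the class of a line. Before normalization,
$$P=L+\mathbb Z(p_1+\dots+p_9).$$
Modulo $P$ and up to a common sign, the period of a class $dh-\sum m_ie_i\in D^\perp$ is $\sum m_ip_i$ (see [10, Section 3]).

If $k=0$ or $k$ is odd, $\overline P$ is a proper subgroup of $\mathbb C$ containing all of the $p_i$. So $\lambda=0$.

Otherwise $L=\mathbb Z+ia\mathbb Z$ for some $a>0$, the oval is $\operatorname{Im}x=a/2$, and $\overline P=\mathbb R+ia\mathbb Z$. Hence $\lambda=v/2$, where $v$ is the alternating sum of the $e_i$ over the points on the oval. The class $v$ lies in $D^\perp$ and has $|v|^2=k$. It is congruent to neither $0$ nor $D$ modulo $2$. Every nonzero class in $E_8/2E_8$ has minimal norm $2$ or $4$, and the norm modulo $4$ is constant on each class. Thus $\operatorname{dist}(\lambda,E_8)^2$ is $\frac12$ for $k=2,6$ and is $1$ for $k=4,8$.

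For the last statement we use the theorem of David and Hirata-Kohno [6]. For an elliptic curve over $\bar{\mathbb Q}$, it bounds a nonzero integral combination of fixed elliptic logarithms of algebraic points from below by a negative power of the height of its coefficients. Applied to $\sum p_i$ and a basis of $L$, it shows that $N$ is Diophantine. ∎

**Remark.** The proof determines the volume of $X-W$, but says nothing about its interior. It would also be interesting to know whether the formula of Theorem 1.2 holds without the Diophantine condition, with $W$ replaced by the largest of the flat neighborhoods provided by [4].
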